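\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\bk}{{\bullet}}
\newcommand{\wt}{{\circ}}
\newcommand{\cp}{{\cup}}
\newcommand{\ca}{{\cap}}
\newcommand{\LP}{\mathcal{LP}}
\newcommand{\SP}{\mathcal{SP}}
\newcommand{\Go}{G_{\rm odd}}
\newcommand{\Ge}{G_{\rm even}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\newcommand{\hf}{\tfrac12}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\title{A multi-parameter refinement of the Razumov--Stroganov correspondence,\\
and a proof of the correspondence on the strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cantini and Sportiello refined the Razumov--Stroganov correspondence by one
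spectral parameter. We extend their theorem to $k$ parameters. Fully-packed
loop configurations (FPL) with $k$ boundary defects, completed by $k$ rows of
integrable tiles, give the ground state of the $O(1)$ Dense Loop Model with
$k$ inhomogeneities, and the passage from the FPL enumerations to this vector
is injective. As a consequence we prove the Razumov--Stroganov conjecture for
vertically symmetric FPL's, its versions for odd width and for U-turn
boundaries, and the refinements with one and two boundary rates proposed by
de~Gier and Rittenberg.
\end{abstract}

\section{Introduction}

The \emph{Razumov--Stroganov correspondence} identifies two probability laws
on non-crossing pairings of $2n$ points, or \emph{link patterns}. The first is
the law of the connections made by the black paths of a uniformly random
\emph{fully-packed loop} configuration (FPL) on the $n\times n$ square. Such
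configurations are in bijection with Alternating Sign Matrices (ASM). The
second is the ground state of the \emph{$O(1)$ Dense Loop Model} on a
cylinder, that is, the null vector of $\sum_{i=1}^{2n}(e_i-1)$, where the
$e_i$ are Temperley--Lieb generators. The equality was conjectured in
\cite{RS1}, after the observations of \cite{BGN}, and was proven by Cantini
and Sportiello \cite{CS1}.

Both models admit spectral parameters, and Di Francesco and Zinn-Justin
showed that their partition functions still agree when all of these are
generic \cite{DZ}. Much less is known pattern by pattern. For one parameter,
Cantini and Sportiello \cite{CS2} found an FPL enumeration that solves the
\emph{scattering equation} $X_1(t)\Psi=R\Psi$, and deduced a conjecture of Di
Francesco \cite{DF1}. Di Francesco also studied the equations with several
parameters \cite{DF2}, and left open the problem of relating the components
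of their solutions to FPL's.

A second family of conjectures concerns the loop model on a strip. Razumov
and Stroganov \cite{RS2}, and independently Pearce, Rittenberg, de Gier and
Nienhuis \cite{PRGN}, conjectured that the null vector of
$\sum_{i=1}^{2m-1}(e_i-1)$ enumerates the \emph{vertically symmetric} FPL's
of size $2m+1$. There are versions for odd width \cite{PRGN}, and for strips
whose boundaries absorb paths \cite{MNGB,dG}. De Gier and Rittenberg refined
the latter by introducing boundary rates \cite{dGR}. Sum rules for such ground
states are known \cite{DF3,ZJ}, but the proofs in \cite{CS1,CS2} rely on the
rotational symmetry of the cylinder. The vertical case is listed as unsolved
in \cite{Sp}, and to our knowledge it has remained so.

In this paper we treat both questions. Remove $k$ rows from the square, and
leave free the colours of the external edges along the cut. In place of the
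missing rows, insert $k$ rows of tiles with parameters $t_1,\dots,t_k$, taken
from a solution of the Yang--Baxter equation. Theorem~\ref{thm.main} states
that the resulting vector satisfies
\[
X_1(t_1)X_2(t_2)\cdots X_k(t_k)\,\Psi=R\,\Psi ,
\]
and that it determines the FPL enumerations by link pattern for \emph{every}
boundary condition along the cut. The theorem holds on the dihedral domains
of \cite{CS2} with at least two corners, and several sides may be free. For
$k=1$ the vector is the one of \cite{CS2}.

Half of a vertically symmetric FPL is a configuration of this kind, with $k$
proportional to the size. This leads to Theorem~\ref{thm.strip}, which proves
the vertical conjecture, its odd-width and U-turn versions, and the
correspondence with two arbitrary boundary rates. The last of these contains
the conjecture for vertically and horizontally symmetric FPL's.

The starting point, as in \cite{CS1,CS2}, is Wieland's gyration \cite{Wie}.
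Gyration near non-alternating boundaries has been studied for FPL's in a
triangle \cite{BFN}. Our main observation is that along a free boundary it
acts on the enumerations by a local \emph{linear} operator, and that this
operator is a special value of an $R$-matrix. The $R$-matrix is a loop form of
the graded Perk--Schultz solution \cite{PS}, a close relative of the one in
\cite{Re}. After this, we borrow three standard ideas of integrability: the
row operators of the algebraic Bethe Ansatz, the three-site conserved charges
of a brick-wall circuit \cite{VZP}, and the fact that odd charges annihilate
integrable boundary states \cite{PPV}. Every identity that we need from these
theories is verified directly.

The results have some limits. The added rows have weights of both signs,
which cannot be avoided for $k=2$ (Section~\ref{sec.special}). On the
$n\times n$ square we obtain up to $n-1$ parameters, not all $2n$. We do not
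treat dihedral domains with a single corner, nor the off-diagonally symmetric
classes mentioned in \cite{Sp}.

\medskip
Section~\ref{sec.TL} introduces the loop model and the local operators.
Section~\ref{sec.FPL} turns gyration into a linear relation. The
multi-parameter correspondence is proven in Section~\ref{sec.main}, and the
conjectures on the strip are deduced in Section~\ref{sec.strip}.

\section{The Temperley--Lieb Algebra and the $O(1)$ Dense Loop Model}
\label{sec.TL}

We first define the ground states that appear in the correspondences. We then
enlarge the space of link patterns by allowing vacant sites.

\subsection{Link patterns on the cylinder and on the strip}

Let $\LP(N)$ be the set of non-crossing pairings of $N$ points, numbered
counter-clockwise on the boundary of a disk. As in \cite{CS2}, the disk may be
punctured. In that case a pattern records the region that contains the
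puncture if $N$ is even, and has one point joined to the puncture if $N$ is
odd. We use the same symbol in the three cases.

The map $\cp_i$ inserts a short arc, whose ends become the points $i$ and
$i+1$. The map $\ca_i$ joins the points $i$ and $i+1$ and removes them. Closed
loops are erased with weight $1$, so that
\begin{equation}\label{eq.TL}
\ca_i\cp_i=\ca_i\cp_{i\pm1}=1 .
\end{equation}
The Temperley--Lieb generators are $e_i=\cp_i\ca_i$. The rotation $R$
increases all labels by one, and $Re_i=e_{i+1}R$. All maps are extended
linearly.

Let $\SP(L)$ be the set of \emph{strip patterns}: non-crossing partial
pairings of $1,\dots,L$, with no unpaired point under an arc. Unpaired points
are regarded as attached to the boundary, and paths with both ends on the
boundary are erased. This defines $e_1,\dots,e_{L-1}$ on $\SP(L)$. The map
$f_-$ removes the arc containing the point $1$, if there is one, and leaves
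its ends unpaired. The map $f_+$ does the same for the point $L$.

\subsection{The scattering equations and the Hamiltonians}

Set
\[
X_i(t)=t+(1-t)e_i,\qquad Y_i(t)=1-(1-t)e_i,
\]
so that $X_i(t)Y_i(t)=t$. For $\bt=(t_1,\dots,t_k)$ with $k\ge1$, the
\emph{scattering equation} on $\mathbb C^{\LP(N)}$ is
\begin{equation}\label{eq.scat}
X_1(t_1)X_2(t_2)\cdots X_k(t_k)\,\Psi=R\,\Psi .
\end{equation}
On $\mathbb C^{\SP(L)}$ we consider the \emph{Hamiltonian}
\begin{equation}\label{eq.H}
H(a,b)=a(f_--1)+\sum_{j=1}^{L-1}(e_j-1)+b(f_+-1).
\end{equation}

\begin{lemma}\label{lem.unique}
For $\bt\in(0,1)^k$, the solutions of \eqref{eq.scat} are the multiples of a
single probability vector $\Psi_{O(1)}(\bt)$. For $a,b\ge0$, the kernel of
$H(a,b)$ is likewise spanned by a probability vector.
\end{lemma}

\begin{proof}
The matrix $R^{-1}X_1(t_1)\cdots X_k(t_k)$ is stochastic. It performs the moves
$R^{-1}$ and $R^{-1}e_1$ with positive probability, and every $e_i$ is a
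product of these moves. The map $e_1e_3\cdots e_{2\lfloor N/2\rfloor-1}$ is
constant on $\LP(N)$. Hence some state is accessible from all states, and the
space of invariant vectors has dimension one. The same argument applies to
the Markov generator $H(a,b)$, since $e_1e_3\cdots e_{2\lfloor L/2\rfloor-1}$
is constant on $\SP(L)$.
\end{proof}

By the exchange relations of \cite{DZ}, $\Psi_{O(1)}(\bt)$ is the ground state
of the inhomogeneous loop model with spectral parameters
$z_j=(qt_j+q^{-1})/(q+q^{-1}t_j)$ for $j\le k$ and $z_j=1$ for $j>k$, where
$q=e^{2\pi i/3}$. We will only use the definition above.

\subsection{Diluted link patterns and the Yang--Baxter equation}

Place some sites on the boundary of the disk, counter-clockwise, which we also
call from left to right. A \emph{diluted pattern} is a word $w$ in the colours
$\bk$ (black) and $\wt$ (white), one for each site, together with a link
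pattern on the black sites. For a linear combination $v$ of diluted patterns,
$v_w$ denotes the component with word $w$. It is a combination of link
patterns, and $\bar v(w)$ denotes the sum of its coefficients.

A \emph{local operator} acts on a few consecutive sites. We write $\theta[w]$
for the term that applies the diagram $\theta$ to the black strands and gives
the sites the new colours $w$. Indices on $\cp$, $\ca$ and $e$ count only the
black strands involved, and are omitted when there is no choice. An index on a
local operator is the position of its leftmost site. Since a diagram sends a
pattern to a pattern, a local operator induces an operator on $\bar v$,
obtained by replacing all diagrams by $1$.

With $\sigma=1-t+t^2$, define three operators on two sites:
\begin{equation}\label{eq.tiles}
\begin{array}{c|c|c|c}
\text{input}&G&U(t)&V(t)\\ \hline
\wt\wt&\cp[\bk\bk]&[\wt\wt]&t[\wt\wt]+\cp[\bk\bk]\\
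\bk\wt&[\wt\bk]&[\bk\wt]+t[\wt\bk]&[\wt\bk]\\
\wt\bk&[\bk\wt]&\sigma[\wt\bk]+t[\bk\wt]&[\bk\wt]\\
\bk\bk&(1-e)[\bk\bk]+\ca[\wt\wt]&(1-t+te)[\bk\bk]&Y(t)[\bk\bk]+\sigma\ca[\wt\wt]
\end{array}
\end{equation}
We call $G=V(0)$ the \emph{gate}. By \eqref{eq.TL}, $G^2=1$.

\begin{lemma}\label{lem.YBE}
On three consecutive sites,
$G_2\,V_1(t)\,U_2(t)=U_1(t)\,V_2(t)\,G_1$.
\end{lemma}

\begin{proof}
Write $\tau=1-t$ and $Y=Y(t)$. Using \eqref{eq.TL} and $\sigma=t+\tau^2=1-t\tau$,
each side acts as follows:
\begin{align*}
\wt\wt\wt&\mapsto t\cp[\wt\bk\bk]+\cp[\bk\wt\bk],\\
\bk\wt\wt&\mapsto[\wt\wt\bk],\\
\wt\bk\wt&\mapsto(t\cp_1+\tau\cp_2)[\bk\bk\bk]+t[\bk\wt\wt]+t^2[\wt\bk\wt],\\
\wt\wt\bk&\mapsto(\sigma\cp_1-\tau^2\cp_2)[\bk\bk\bk]+\sigma[\bk\wt\wt]+\sigma t[\wt\bk\wt],\\
\bk\bk\wt&\mapsto Y[\bk\wt\bk]+(t+\tau^2e)[\wt\bk\bk]+t\ca[\wt\wt\wt],\\
\bk\wt\bk&\mapsto tY[\bk\wt\bk]+\sigma Y[\wt\bk\bk]+\sigma\ca[\wt\wt\wt],\\
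\wt\bk\bk&\mapsto(\tau+te)[\bk\bk\wt],\\
\bk\bk\bk&\mapsto\tau\big(1-\tau(e_1+e_2-e_2e_1)-te_1e_2\big)[\bk\bk\bk]\\
&\qquad+(\sigma\ca_2-\tau^2\ca_1)[\bk\wt\wt]+\sigma(\tau\ca_1+t\ca_2)[\wt\bk\wt].
\qedhere
\end{align*}
\end{proof}

On $2M$ cyclically ordered sites, set $\Go=G_1G_3\cdots G_{2M-1}$ and
$\Ge=G_2G_4\cdots G_{2M}$. A vector $v$ is \emph{stationary} if $\Ge\Go v=v$.

\section{Fully-packed loops}\label{sec.FPL}

We now describe the domains, and show that their FPL enumerations are
stationary vectors.

\subsection{Dihedral domains with a free arc}

Let $\Lambda$ be a graph drawn in a disk, with $2M$ external edges, or
\emph{legs}, numbered counter-clockwise. All internal vertices have degree
$4$, except for at most one of degree $2$. The faces between consecutive legs
are \emph{boundary faces}, and the others are \emph{inner faces}. We call
$\Lambda$ \emph{dihedral} if every inner face has at most four sides, and every
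boundary face has either two vertices of degree $4$ joined by an edge, or a
single vertex of degree $4$. In the last case the face is a \emph{corner}.

If there is a vertex of degree $2$, it is the puncture. Otherwise a puncture
may be placed in an inner face with at most two sides. These are the
properties of the domains of \cite{CS2} that we use. Rectangles of the square
grid are the basic example, and suffice for the applications to the strip.

An \emph{FPL} is a colouring of the edges in black and white such that, at
each internal vertex, half of the edges are black. The colours of the legs and
the black paths between them define a diluted pattern.

Two distinct corners split the legs into a \emph{free arc} $1,\dots,\ell$ and
a \emph{fixed arc} $\ell+1,\dots,2M$. We assume that the fixed arc has at least
two legs. The free arc may contain further corners. Let $F_+$ be the sum of
the diluted patterns of all FPL's whose fixed legs are coloured as in the
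\emph{reference word} $\bk\wt\bk\wt\cdots\bk\wt$. Define $F_-$ in the same way
from the reference word $\wt\bk\wt\bk\cdots\wt\bk$. A \emph{defect} is a site
whose colour differs from its reference colour, and $F_\pm^{(k)}$ is the part
of $F_\pm$ with $k$ defects.

\subsection{Wieland gyration as a linear relation}

We recall the local gyration of an inner face \cite{Wie}, \cite[Section
3.3]{CS2}. It exchanges the colours of the edges of the face, except that it
fixes an alternately coloured square or punctured bigon. This involution
replaces the number $d$ of black edges at each angle of the face by $2-d$. It
preserves the way in which black paths inside the face join the angles with
$d=1$, including their position relative to the puncture.

\begin{proposition}\label{prop.gyr}
For every $k$, we have $\Go F_+^{(k)}=F_-^{(k)}$ and $\Ge F_-^{(k)}=F_+^{(k)}$.
In particular $F_+^{(k)}$ is stationary.
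\end{proposition}

\begin{proof}
All internal degrees are even, so the faces split into two checkerboard
classes. Let $\mathcal C$ be the class containing the boundary faces between
the legs $2j-1$ and $2j$. Each edge lies on exactly one face of $\mathcal C$.

Prescribe the number $d$ at every angle of every face in $\mathcal C$. The FPL
condition says that the two values at a vertex of degree $4$ sum to $2$, and
that $d=1$ at the vertex of degree $2$. Given these values, the faces of
$\mathcal C$ are coloured independently. Black paths pass from one face to
another exactly at the vertices of degree $4$ with $d=1$. The contribution to
$F_\pm$ is therefore obtained by gluing, at these vertices, one sum of diagrams
$S^\pm_d$ for each face. For a boundary face, $S_d^\pm$ joins the angles with
$d=1$ to the two legs.

The involution $d\mapsto2-d$ preserves the FPL condition and the gluing
vertices. By local gyration it also preserves the sum of each inner face. So
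$\Go F_+=F_-$ will follow if $GS^+_d=S^-_{2-d}$ for each boundary face in
$\mathcal C$. If both legs are free, the non-zero sums are
\begin{gather*}
S_{22}=\cp[\bk\bk],\qquad S_{00}=[\wt\wt],\qquad S_{11}=[\bk\bk]+\ca[\wt\wt],\\
S_{21}=S_{10}=[\bk\wt],\qquad S_{12}=S_{01}=[\wt\bk]
\end{gather*}
for a face with two vertices, and
\[
S_2=\cp[\bk\bk],\qquad S_0=[\wt\wt],\qquad S_1=[\bk\wt]+[\wt\bk]
\]
for a corner. The identity is read from \eqref{eq.tiles}. In particular,
\[
GS_{11}=(1-e)[\bk\bk]+\ca[\wt\wt]+e[\bk\bk]=S_{11}.
\]

If some leg is fixed, $S^\pm_d$ consists of those terms above in which the
fixed legs have the right colour. When both legs are fixed, $G$ exchanges
$[\bk\wt]$ and $[\wt\bk]$, as required. When only one is fixed, the face is a
corner. There $G$ sends each of the terms $\cp[\bk\bk]$, $[\wt\wt]$,
$[\bk\wt]$, $[\wt\bk]$ to a term with both colours reversed, again as required.

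The other checkerboard class gives $\Ge F_-=F_+$. Finally, a gate on two sites
with opposite reference colours preserves the number of defects, provided that
these reference colours are exchanged. This gives the statement for each $k$.
\end{proof}

\section{The Razumov--Stroganov correspondence with several parameters}
\label{sec.main}

In this section we attach the spectral parameters to the FPL enumerations,
and prove that the result solves \eqref{eq.scat}.

\subsection{The correspondence for FPL's with $k$ defects}

Consider a sequence of sites going once around the disk, starting from a cut.
Each site has a \emph{type}, $B$ or $W$, according as its reference colour is
black or white. Let $M$ be the number of sites of type $B$. For $F_+$ the
sequence is $BWBW\cdots BW$, and the cut precedes the leg $1$.

We \emph{add a row with parameter $t$} as follows. Create a white auxiliary
site at the right end, and carry it to the left end by exchanging it with each
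site in turn. The exchange with a site of type $B$ is performed by $V(t)$, and
the exchange with a site of type $W$ by $U(t)$. In both cases the left output
is the new auxiliary site, and the right output inherits the type. Keep only
the terms in which the auxiliary site arrives black. This black point stays at
the left of the sequence, and takes no part in later rows.

If a black auxiliary site counts as a defect, then $U$ and $V$ conserve the
number of defects. Each row therefore removes one defect from the sequence.
Let $v$ have $k$ defects, and add rows with parameters $t_1,\dots,t_k$, in this
order. No defect is left, and the black points are the $k$ auxiliary ones,
followed by the $M$ sites of type $B$. Numbering them from left to right, we
obtain a vector
\[
\Phi(v)\in\mathbb C[t_1,\dots,t_k]^{\LP(N)},\qquad N=M+k .
\]
Sites at the right end that have their reference colour are crossed with
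weight $1$ and stay unchanged. Thus, for $F_+^{(k)}$, the rows need only run
along the free arc. Define
\[
\Psi_\Lambda(\bt)=\Phi\big(F_+^{(k)}\big),
\]
and let $Z_\Lambda(\bt)$ be the sum of the components of this vector.

\begin{theorem}\label{thm.main}
For every dihedral domain with a free arc, and every $k\ge1$, the vector
$\Psi_\Lambda(\bt)$ satisfies the scattering equation \eqref{eq.scat}. Hence
\[
\Psi_\Lambda(\bt)=Z_\Lambda(\bt)\,\Psi_{O(1)}(\bt).
\]
Moreover $\Psi_\Lambda(\bt)$ determines, for every boundary condition with $k$
defects on the free arc, the number of FPL's with each link pattern.
\end{theorem}

Say that a vector on $2M$ sites is \emph{pinned} if the sites $2M-1$ and $2M$
are coloured $\bk\wt$ in all of its terms. The vector $F_+^{(k)}$ is pinned, and
it is stationary by Proposition~\ref{prop.gyr}. In view of
Lemma~\ref{lem.unique}, the theorem follows from two lemmas. Both concern
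vectors with $k\ge1$ defects on the sequence $BWBW\cdots BW$.

\begin{lemma}\label{lem.scat}
If $v$ is stationary and pinned, then $\Phi(v)$ satisfies \eqref{eq.scat}.
\end{lemma}

\begin{lemma}\label{lem.inj}
The map $\Phi$ is injective.
\end{lemma}

The proofs use three properties of $\Phi$, valid for any sequence of types.
\begin{itemize}
\item[(P1)] Apply a gate to consecutive sites of types $BW$, not separated by
the cut, and declare their new types to be $WB$. Then $\Phi$ does not change.
\item[(P2)] Adding a white site of type $W$ at the right end does not change
$\Phi$. Adding one at the left end multiplies $\Phi$ by $t_1\cdots t_k$.
\item[(P3)] Suppose that the last site has type $B$ and is black in all terms.
Moving it across the cut, to the left end, replaces $\Phi$ by
$Y_k(t_k)\cdots Y_1(t_1)R\,\Phi$.
\end{itemize}
For (P1), Lemma~\ref{lem.YBE} moves the gate through all the rows. It then acts
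on $\bk\wt$, and does not alter the link pattern. For (P2), a row can leave a
white site of type $W$ with a black auxiliary site only through the term
$t[\bk\wt]$ of $U(t)$, and the site stays white. For (P3), a row can leave a
black site of type $B$ with a black auxiliary site only through the term
$Y(t)[\bk\bk]$ of $V(t)$. So the point $N\equiv0$ is crossed successively by the
$k$ auxiliary points. After renumbering, $\Phi$ becomes
$R\,Y_{k-1}(t_k)\cdots Y_0(t_1)\Phi$, which is the stated expression.

\begin{proof}[Proof of Lemma~\ref{lem.scat}]
By (P1), $\Phi(\Go v)=\Phi(v)$. Since $v$ is pinned, the last site of $\Go v$,
which has type $B$, is black. Move it across the cut. By (P3), the image under
$\Phi$ becomes $Y_k(t_k)\cdots Y_1(t_1)R\,\Phi(v)$.

No gate of $\Ge$ is now separated by the cut, so applying $\Ge$ does not change
this image. By stationarity the result is $v$, with its last site, a white
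site of type $W$, moved to the left end. By (P2),
\[
Y_k(t_k)\cdots Y_1(t_1)R\,\Phi(v)=t_1\cdots t_k\,\Phi(v).
\]
Multiplying by $X_1(t_1)\cdots X_k(t_k)$ gives \eqref{eq.scat}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.inj}]
Add $M$ white sites of type $W$ at the right end. Then use gates to move all
the sites of type $B$ to the right of those of type $W$, beginning with the
rightmost one. These operations are injective and preserve $\Phi$.

A site of type $B$ is black after crossing a white site, and it crosses further
white sites without changing them. By induction, the $j$-th site to be moved
finds the $j$-th added site, and all later ones, still white. So at the end all
the sites of type $B$ are black, and the defects are $k$ black sites of type
$W$, at positions $\bi=(i_1<\dots<i_k)$. Let $u_\bi\in\mathbb C^{\LP(N)}$ be the
corresponding component. Then
\[
\Phi(v)=\sum_\bi W_\bi(\bt)\,u_\bi ,
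\]
where $W_\bi(\bt)$ is a combination of diagrams on the first $k$ strands, built
from the tiles $U$ alone. Let $\lambda(\bi)$ be the partition
$(i_k-k,\dots,i_1-1)$. We claim that
\begin{equation}\label{eq.schur}
W_\bi(\bt)=s_{\lambda(\bi)}(\bt)\cdot1+(\text{terms of higher total degree}),
\end{equation}
where $s_\lambda$ is the Schur polynomial.

The tile $U(t)$ has two exchange terms, each of weight $t$. Call an exchange
\emph{horizontal} if the auxiliary site is the black one, and \emph{vertical}
otherwise. All other terms reduce to the identity diagram at $t=0$. Suppose
that a row takes $m$ black sites at positions $i_j$ to $m-1$ black sites at
positions $i'_j$. The total displacement $\sum i_j-\sum i'_j$ is the number of
tiles from which the auxiliary site leaves black. These tiles are the
horizontal exchanges, together with the $m$ tiles that receive a black site,
except for the vertical exchanges. Hence, in this row,
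\[
\#\text{horizontal}-\#\text{vertical}=|\lambda(\bi)|-|\lambda(\bi')| .
\]
Summing over the rows, every term of $W_\bi$ has degree at least
$|\lambda(\bi)|$. Equality holds exactly when there is no vertical exchange and
all the other tiles contribute their constant terms. A row without vertical
exchanges exists, and is unique, exactly when $i_j\le i'_j<i_{j+1}$ for all
$j<m$. This says that $\lambda(\bi')$ interlaces $\lambda(\bi)$. The terms of
lowest degree therefore form the Gelfand--Tsetlin expansion of
$s_{\lambda(\bi)}$, and \eqref{eq.schur} follows.

If $v\ne0$, let $r$ be the least value of $|\lambda(\bi)|$ with $u_\bi\neq0$. The
part of degree $r$ of $\Phi(v)$ is
$\sum_{|\lambda(\bi)|=r}s_{\lambda(\bi)}(\bt)u_\bi$. It is not zero, because Schur
polynomials are linearly independent.
\end{proof}

The two lemmas apply to vectors other than FPL enumerations. This gives the
form of the theorem that we use in Section~\ref{sec.strip}.

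\begin{corollary}\label{cor.rigid}
Let $v$ be stationary and pinned, with $k\ge1$ defects. If $\bar v=0$, then
$v=0$.
\end{corollary}

\begin{proof}
The sum of the components of $\Phi(v)$ depends linearly on $\bar v$, so it
vanishes. By Lemmas~\ref{lem.scat} and~\ref{lem.unique}, $\Phi(v)=0$ on
$(0,1)^k$, hence identically. Now apply Lemma~\ref{lem.inj}.
\end{proof}

\subsection{Specialisations to the square and to $k=1$}\label{sec.special}

When all diagrams are replaced by $1$, and colours are described in terms of
defects, $U(t)$ and $V(t)$ become the same tile of the 6-Vertex Model. Its
weight is $1$ if there are zero or two incoming defects, and $t$ if a single
defect goes straight on. It is $1$ if the defect turns into the row, and
$1-t+t^2$ if it turns out of it. So $Z_\Lambda(\bt)$ is an ordinary 6-Vertex
partition function.

In particular, let $\Lambda$ be the rectangle with $n-k$ rows and $n$ columns,
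with the bottom side free and $1\le k<n$. Then $N=2n$, and $Z_\Lambda(\bt)$ is the
domain-wall partition function of the $n\times n$ square, with spectral
parameters on $k$ rows. Theorem~\ref{thm.main} resolves this partition function
according to link patterns.

Take $k=1$, and suppose that adding a line along the free arc of $\Lambda$
produces a domain of \cite{CS2}. The position $h$ of the defect is the
refinement position of that paper, and it receives the weight $t^{h-1}$. Thus
$\Psi_\Lambda(t)$ and the vector of \cite[Theorem 4.1]{CS2} have the same sum and
solve the same equation, so they are equal.

For $n=3$ and $k=2$, the three FPL's on the $1\times3$ rectangle give, with
$p=1-t_1+t_1t_2$,
\[
\begin{array}{c|c|c|c|c}
(16)(25)(34)&(16)(23)(45)&(14)(23)(56)&(12)(34)(56)&(12)(36)(45)\\ \hline
p&(t_1+t_2)\,p&t_1t_2\,p&t_1(1+t_1t_2)&t_1^2
\end{array}
\]
The sum of the components is the doubly refined enumeration of $3\times3$
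ASM's. Since $p$ has a negative coefficient, no weighting of FPL's by
monomials can produce this vector.

\section{From the multi-parameter correspondence to the conjectures on the
strip}\label{sec.strip}

Consider a rectangle in which some consecutive sides are \emph{walls}. The
other sides have alternating boundary conditions, with $L$ black legs numbered
counter-clockwise. An FPL defines a pattern in $\SP(L)$, in which a leg is
unpaired when its black path ends on a wall. We write $\Psi$ for the sum of
these patterns, with the weights specified below.

\begin{theorem}\label{thm.strip}
\leavevmode
\begin{itemize}
\item[(i)] Take $m$ rows and $2m+1$ columns, with the wall at the bottom.
Suppose that either $L=2m$ and all the legs of the wall are white, or $L=2m+1$
and exactly one of them, at any position, is black. Then $H(0,0)\Psi=0$.
\item[(ii)] Take $m$ rows and $2m$ columns with the wall at the bottom, or the
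$2m\times2m$ square with two adjacent walls, so that $L=2m$. Join the legs of
each wall in consecutive pairs by U-turn edges, and give each black U-turn a
weight $\alpha$. Then $H(0,0)\Psi=0$.
\item[(iii)] Take $L$ rows and $L+1$ columns, with walls at the top and on the
right. Let the $2L+1$ alternating legs begin and end with white. Let all the
legs of the walls be black, except that the top leg of the last column is white
when $L$ is even. Give an FPL the weight
$a^{\lfloor n_1/2\rfloor}b^{\lfloor n_2/2\rfloor}$, where $n_1$ is the number of
vertices of the top row that a black path crosses vertically, and $n_2$ is the
number of vertices of the last column that a black path crosses horizontally.
Then $H(a,b)\Psi=0$.
\end{itemize}
\end{theorem}

For non-negative weights, Lemma~\ref{lem.unique} shows that $\Psi$, divided by
the total weight, is the ground state.

In a vertically symmetric FPL of size $2m+1$ the axis is a straight line, which
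we take to be black. Each half is then, after a quarter turn, a configuration
as in (i) with $L=2m$. This case is the conjecture of \cite{RS2,PRGN}, and the
case $L=2m+1$ is the odd-width conjecture of \cite{PRGN}. The domains in (ii)
are those of Kuperberg's UASM's and UUASM's \cite{Ku}.

The shapes and weights in (iii) follow \cite{dGR}. For $b=0$ the last column is
frozen, and removing it leaves the $L\times L$ patch that describes vertically
and horizontally symmetric ASM's of size $2L+3$. This gives the one-boundary
conjecture of \cite{dGR}, and for $a=1$ the mixed-boundary conjecture of
\cite{MNGB,dG}.

All three parts come from a single family of linear relations, which we
derive first.

\subsection{A conserved charge that annihilates the enumerations}

Let $\nu=\cp_2-\cp_1$, from one strand to three, and $\nu^*=\ca_2-\ca_1$, from
three strands to one. By \eqref{eq.TL}, for $i=1,2$,
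\begin{equation}\label{eq.nu}
\nu^*\cp_i=0,\qquad\ca_i\nu=0,\qquad(1-e_1)\cp_2=\nu,\qquad
(1-e_1)e_2(1-e_1)=\nu\nu^* .
\end{equation}
Define a local operator $D$ on three sites by its components:
\begin{equation}\label{eq.D}
\begin{aligned}
(Dv)_{\wt\wt\wt}&=(Dv)_{\wt\bk\wt}=0,&
(Dv)_{\bk\wt\bk}&=(e-1)v_{\bk\wt\bk},\\
(Dv)_{\wt\bk\bk}&=(1-e)v_{\bk\bk\wt},&
(Dv)_{\bk\bk\wt}&=(1-e)v_{\wt\bk\bk},\\
(Dv)_{\wt\wt\bk}&=\nu^*v_{\bk\bk\bk},&
(Dv)_{\bk\wt\wt}&=-\nu^*v_{\bk\bk\bk},\\
(Dv)_{\bk\bk\bk}&=\nu\,(\nu^*v_{\bk\bk\bk}+v_{\wt\wt\bk}-v_{\bk\wt\wt}).
\end{aligned}
\end{equation}
Here the colours of the other sites are the same on both sides. The
left--right reflection changes the signs of $\nu$ and $\nu^*$, so it leaves $D$
invariant. On $2M\ge4$ cyclically ordered sites, set
\[
Q=\sum_{x=1}^{2M}(-1)^{x+1}D_x .
\]

\begin{lemma}\label{lem.Q}
The operator $Q$ anticommutes with $\Go$ and with $\Ge$.
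\end{lemma}

\begin{proof}
Introduce three reflection-invariant operators on two sites:
\[
\begin{array}{c|cccc}
&\wt\wt&\bk\wt&\wt\bk&\bk\bk\\ \hline
K&\hf[\wt\wt]&[\wt\bk]&[\bk\wt]&(e-\hf)[\bk\bk]\\
\kappa&\cp[\bk\bk]&\hf[\bk\wt]&\hf[\wt\bk]&\ca[\wt\wt]\\
\rho&0&0&0&\hf(1-e)[\bk\bk]
\end{array}
\]
From \eqref{eq.tiles} and \eqref{eq.nu}, the operator $G_1K_2G_1$ acts by
\begin{align*}
\wt\wt\wt&\mapsto\cp[\wt\bk\bk],&
\wt\bk\wt&\mapsto\hf[\wt\bk\wt],\\
\bk\wt\wt&\mapsto\cp_1[\bk\bk\bk],&
\wt\wt\bk&\mapsto\nu[\bk\bk\bk]+\hf[\wt\wt\bk],\\
\bk\bk\wt&\mapsto(1-e)[\wt\bk\bk]+\hf e[\bk\bk\wt],&
\wt\bk\bk&\mapsto(1-e)[\bk\bk\wt]+\ca[\wt\wt\wt],\\
\bk\wt\bk&\mapsto(e-\hf)[\bk\wt\bk],&
\bk\bk\bk&\mapsto\big(\nu\nu^*-\hf(1-e_1)\big)[\bk\bk\bk]
+\nu^*[\wt\wt\bk]+\ca_1[\bk\wt\wt].
\end{align*}
Comparison with \eqref{eq.D} gives the first of the identities
\[
D=G_1K_2G_1+\rho_1-\kappa_2=G_2K_1G_2+\rho_2-\kappa_1 ,
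\]
and the second is its reflection. Use the first for $D_{x-1}$ and the second
for $D_x$, with $x$ even. The terms $\kappa_x$ cancel and the terms $\rho$
telescope, leaving
\[
Q=\sum_{x\text{ even}}\big(G_{x-1}K_xG_{x-1}-G_{x+1}K_xG_{x+1}\big).
\]
Conjugation by $\Go$ exchanges the two terms of each summand, so
$\Go Q\,\Go=-Q$. A shift by one site changes the sign of $Q$ and turns $\Go$ into
$\Ge$, which gives the other relation.
\end{proof}

\begin{proposition}\label{prop.Q}
Let $\Lambda$ be a dihedral domain whose fixed arc has at least five legs, and
let $F$ be $F_+$ or $F_-$. For every word $w$ other than the reference word,
\begin{equation}\label{eq.master}
\sum_{x=1}^{2M}(-1)^{x}\,(D_xF)_w=0 .
\end{equation}
\end{proposition}

\begin{proof}
The operator $D$ either keeps the colours, or moves a black site by two steps,
or reverses two adjacent sites of equal colour. So $Q$ preserves the number of
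defects, and it suffices to prove that $v=QF_+^{(k)}$ vanishes for $k\ge1$.
Indeed, we then also have $QF_-^{(k)}=-\Go v=0$.

By Lemma~\ref{lem.Q} and Proposition~\ref{prop.gyr}, $v$ is stationary. Each of
$1-e$, $\nu$ and $\nu^*$ becomes zero when diagrams are replaced by $1$, so
$\bar v=0$.

The fixed arc contains four consecutive legs coloured $\wt\bk\wt\bk$. Shift the
labels by an even amount, so that these are $-2,-1,0,1$ modulo $2M$. We check
that the four terms of $Q$ that involve $-1$ or $0$ preserve their colours. The
term $D_{-3}$ acts on $\wt\wt\bk$ or $\bk\wt\bk$, and leaves the last site black.
The term $D_{-2}$ gives zero, and $D_{-1}$ changes no colour. The term $D_0$ gives
zero if the leg $2$ is white. If that leg is black, it is free, so the legs $1$
and $2$ meet at a corner. They are then joined by a short arc, and $1-e$ gives
zero again. Hence $v$ is pinned, and $v=0$ by Corollary~\ref{cor.rigid}.
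\end{proof}

We apply \eqref{eq.master} with the walls as the free arc, summing over the
words $w$ allowed on them with their weights. The triples of fixed legs
coloured $\bk\wt\bk$ all have the same sign, which we take to be positive. They
contribute $\sum_{j=1}^{L-1}(e_j-1)\Psi$, while the triples coloured $\wt\bk\wt$
contribute nothing. It remains to evaluate the triples that meet a wall. For
this we need some properties of corners.

\begin{lemma}\label{lem.corner}
Let $-1,0,1,2$ be consecutive legs of a rectangle, with $0$ and $1$ at a corner.
For (b) and (c), assume that the sides have length at least $2$.
\begin{itemize}
\item[(a)] If the legs $0$ and $1$ are black, they are joined by a short arc.
\item[(b)] The components $F_{\bk\wt\bk\bk}$ and $F_{\bk\bk\wt\bk}$ lie in
$\operatorname{im}\cp_1+\operatorname{im}\cp_2$.
\item[(c)] If the four legs are free, then $(1-e)F_w$ is the same for
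$w=\bk\bk\wt\wt$, $\bk\wt\bk\wt$, $\wt\bk\wt\bk$ and $\wt\wt\bk\bk$.
\end{itemize}
In (b) and (c), the colours of all other legs are prescribed.
\end{lemma}

\begin{proof}
Part (a) is clear. In (b) and (c), one black path enters at the corner vertex,
and continues to the vertex of the leg $-1$ or to that of the leg $2$. If that
leg is black, the path exits there. This proves (b). In (c), such
configurations are annihilated by $1-e$. In the remaining ones, each of the two
neighbours of the corner vertex has exactly one black edge among its two other
edges, and the two strands continue along these edges. This description is the
same for the four words.
\end{proof}

\subsection{Proof of the vertical Razumov--Stroganov conjecture}

\begin{proof}[Proof of Theorem~\ref{thm.strip}(i)]
The fixed arc has $4m+1\ge5$ legs.

Let $L=2m$. The wall is white, and so are the two fixed legs next to it. The
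triples that meet the wall are coloured $\wt\wt\wt$, except for one $\bk\wt\wt$ and
one $\wt\wt\bk$ at its ends. By \eqref{eq.D}, these two involve a component of $F$
in which their middle leg is black. That leg is fixed and white, so the
component is zero. Thus \eqref{eq.master} reads $H(0,0)\Psi=0$.

Let $L=2m+1$. Number the legs of the wall $1,\dots,2m+1$, so that the fixed legs
$0$ and $2m+2$ are black. Counting the black half-edges on the two sublattices
shows that the black leg of the wall has an odd position $y$. Sum
\eqref{eq.master} over all odd $y$.

A triple inside the wall that starts at an even position is coloured
$\wt\wt\wt$ or $\wt\bk\wt$, and gives zero. One that starts at an odd position $x$
gives $-\nu^*F_{\bk\bk\bk}$ for $y=x$ and $\nu^*F_{\bk\bk\bk}$ for $y=x+2$. These
involve the same component of $F$, and cancel.

At the left end, the triple $(-1,0,1)$ is coloured $\wt\bk\wt$ or $\wt\bk\bk$, and
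the triple $(0,1,2)$ is coloured $\bk\bk\wt$ or $\bk\wt\wt$. The first colouring
gives zero. The next two involve components in which a fixed leg has the wrong
colour. The last gives $-\nu^*F_{\bk\bk\bk}$, which vanishes by
Lemma~\ref{lem.corner}(a) and \eqref{eq.nu}. The right end is symmetric.
\end{proof}

\subsection{U-turn boundaries}

\begin{proof}[Proof of Theorem~\ref{thm.strip}(ii)]
For $m=1$ only one pattern occurs, so let $m\ge2$. Cut the U-turns. The vector
$\Psi$ is obtained from $F$ by closing each pair of legs of the wall, with weight
$1$ if it is $\wt\wt$, with $\alpha\ca$ if it is $\bk\bk$, and with weight $0$
otherwise. We apply the same operation to \eqref{eq.master}.

Consider two consecutive U-turns, on the legs $1,2,3,4$. For the triple
$(1,2,3)$, the words $\wt\wt\wt\wt$, $\bk\bk\wt\wt$ and $\bk\bk\bk\bk$ give zero,
because $\ca(1-e)=0$ and $\ca_1\nu=0$. The word $\wt\wt\bk\bk$ gives
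$\alpha(\ca\ca_2-\ca\ca_1)F_{\bk\bk\bk\bk}$. This expression is invariant under
reflection, so it is also the contribution of the triple $(2,3,4)$. The two
triples have opposite signs, and cancel.

There remain two triples at each end of the free arc. Up to reflection, let
the legs $-1,0$ be fixed, and let the legs $1,2$ form a U-turn. Suppose first
that the leg $0$ is black. Then the triple $(-1,0,1)$ gives zero, since
$\wt\bk\bk$ requires a component with the leg $-1$ black. The triple $(0,1,2)$
gives zero by Lemma~\ref{lem.corner}(a) if it is $\bk\wt\wt$, and by $\ca_2\nu=0$ if
it is $\bk\bk\bk$.

Suppose now that the leg $0$ is white. The triple $(0,1,2)$ gives zero, since
$\ca(1-e)=0$. The triple $(-1,0,1)$ gives zero if it is $\bk\wt\wt$, since this
requires the leg $0$ to be black. If it is $\bk\wt\bk$, it gives
\[
\alpha\,\ca_2(e_1-1)F_{\bk\wt\bk\bk}=-\alpha\,\nu^*F_{\bk\wt\bk\bk},
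\]
which vanishes by Lemma~\ref{lem.corner}(b) and \eqref{eq.nu}.
\end{proof}

\subsection{The correspondence with two boundary rates}

\begin{proof}[Proof of Theorem~\ref{thm.strip}(iii)]
For $L=1$ there is nothing to prove. For $L=2$ there are three FPL's, which give
weight $1$ to the arc $(12)$ and weight $a+b$ to the pattern without arcs, as
required. Let $L\ge3$. Since the claim is polynomial in $a$ and $b$, we may
assume that $a=s^2$ and $b=s'^2$, with $s,s'>0$.

Delete the top row and the last column. The remaining rectangle has a fixed
arc of $2L-1$ legs, beginning and ending with black, and two free sides. Since
$D$ is invariant under reflection, we may read the legs clockwise, first along
the top and then down the right side.

Record the colours of the edges along the deleted lines by $|0\rangle$ for white
and $|1\rangle$ for black. Apart from the corner vertex, each deleted vertex has
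a black leg on the wall and exactly one other black edge. A vertex of the top
row is therefore described by the matrix
\[
A_\bk=s\,\kb00\qquad\text{or}\qquad A_\wt=\kb01+\kb10 ,
\]
according to the colour of the free leg below it. A vertex of the last column
is described by the same matrices with $s'$ in place of $s$, denoted by $A'$.
For the corner vertex, set
\[
J=\kb00\quad(L\text{ odd}),\qquad J=s'\kb10+s\kb01\quad(L\text{ even}).
\]
Let $\delta$ be the map that attaches all the black free legs to the wall. Then
\begin{equation}\label{eq.mps}
s\,\Psi=\sum_w\langle0|A_{w_1}\cdots A_{w_L}\,J\,A'_{w_{L+1}}\cdots
A'_{w_{2L-1}}|0\rangle\;\delta F_w .
\end{equation}
To check the weights, note that $n_2$ is always even. If $L$ is odd, then $n_1$
is odd. If $L$ is even, the first term of $J$ is a horizontal crossing of the
corner vertex, with $n_1$ odd, and the second is a turn, with $n_1$ even.

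The reference word has weight zero in \eqref{eq.mps}, because
$\langle0|A_\wt A_\bk=0$. We can thus sum \eqref{eq.master} with these weights and
apply $\delta$. Note that $\delta\nu=0$ when the three strands of $\nu$ end on free
legs.

\smallskip
\emph{Triples inside a wall.} The word $\bk\wt\bk$ has weight zero, and
$\bk\bk\bk$ gives zero because $\delta\nu=0$. The words $\wt\wt\bk$ and $\bk\wt\wt$
cancel, because $A_\wt^2=1$. On the top side, what remains is
\[
s^2\,\kb10\,\delta(1-e)F_{\bk\bk\wt}+s^2\,\kb01\,\delta(1-e)F_{\wt\bk\bk}.
\]
Let $O_x$ be the sum \eqref{eq.mps}, modified as follows: the legs $x,x+1$ are
black, their two matrices are replaced by $s^2\kb11$, and $1-e$ is applied to
their strands. The triple starting at $x$ then contributes $O_x+O_{x+1}$. The
same holds on the right side, with $s'$ in place of $s$. So the alternating sum
telescopes on each wall. The terms $O_x$ at the two ends of the free arc vanish,
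since $\langle0|1\rangle=0$. Only the two terms next to the corner between the
walls survive.

\smallskip
\emph{The corner between the walls.} Label the four legs around it $-1,0,1,2$.
Up to a common sign, we have to evaluate
\begin{equation}\label{eq.junction}
-O_{-1}+O_1+T_{-1}-T_0 ,
\end{equation}
where $T_x$ is the contribution of the triple starting at $x$. By
Lemma~\ref{lem.corner}(a,b), \eqref{eq.nu} and $\delta\nu=0$, the only components of
$F$ that contribute are the four of Lemma~\ref{lem.corner}(c). They enter through
the common vector $\delta(1-e)F_w$. Its coefficient is a matrix that replaces the
product $AAJA'A'$ in \eqref{eq.mps}. Writing $J_{ij}=\langle i|J|j\rangle$, these
matrices are
\begin{align*}
O_{-1}&:\ s^2\,\kb11J,&
T_{-1}&:\ ss'\big(J_{00}\kb11-J_{10}\kb01\big),\\
O_{1}&:\ s'^2\,J\kb11,&
T_{0}&:\ ss'\big(J_{00}\kb11-J_{01}\kb10\big).
\end{align*}
The two terms of $T_{-1}$ come from the colourings $\wt\bk\bk$ and $\bk\wt\bk$ of the
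triple, with the leg $2$ white, and $T_0$ is the reflected expression. As
$J_{11}=0$, the coefficient in \eqref{eq.junction} is
\[
(s'J_{01}-sJ_{10})\big(s\,\kb10+s'\kb01\big).
\]
It vanishes for both choices of $J$.

\smallskip
\emph{The ends of the free arc.} Let $-1,0$ be the last two legs of the right
side, and let $1,2$ be the next fixed legs, coloured $\bk\wt$. The leg $1$ is the
point $L$ of the strip pattern. The triple $(0,1,2)$ gives zero, since
$\bk\bk\wt$ requires a component with the leg $2$ black.

The triple $(-1,0,1)$ has positive sign. The colouring $\bk\wt\bk$ has weight
zero, $\wt\wt\bk$ gives zero by Lemma~\ref{lem.corner}(a), and $\wt\bk\bk$ requires
the leg $1$ to be white. For the same reasons,
$(DF)_{\bk\bk\bk}=\nu F_{\wt\wt\bk}$. Attaching the first two strands of $\nu$ to the
wall produces $f_+-1$. Moreover
$A'_\bk A'_\bk|0\rangle=b\,A'_\wt A'_\wt|0\rangle$. So this triple contributes
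$b(f_+-1)$ applied to the part of \eqref{eq.mps} in which the legs $-1$ and $0$ are
white. In the rest of \eqref{eq.mps} the leg $0$ is black. The point $L$ is then
unpaired, by Lemma~\ref{lem.corner}(a), and $f_+-1$ gives zero. The contribution is
therefore $b(f_+-1)\,s\Psi$.

By reflection, the other end of the free arc contributes $a(f_--1)\,s\Psi$.
Adding the triples of the fixed arc, we obtain $H(a,b)\Psi=0$.
\end{proof}

\end{document}
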